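\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{float,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\eps}{\varepsilon}
\newcommand{\local}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\inc}{\operatorname{inc}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1:}}

\title{Optimal Locality and Optimal Diameter for\\ Nash-Williams Forest Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study decompositions of an $n$-vertex multigraph of arboricity $a$ into $k=(1+\eps)a$ forests, for any integer $k\ge a+1$. Harris, Su and Vu [PODC '21] gave randomized \local{} algorithms for $k\ge a+3$. The fastest of these uses $O(\frac{\log^3 n}{\eps})$ rounds and needs $k-a=\Omega(\log n)$. For constant $k-a$, their running time is polynomial in the maximum degree. We determine both the round complexity and the best possible tree diameter, up to constant factors. With $\Lambda=\frac{\log(1+\eps n)}{\log(1+\eps)}$, which is $O(\frac{\log n}{\eps})$ for $\eps\le1$, we obtain:
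\begin{itemize}
\item A deterministic $O(\Lambda)$-round algorithm for every $k\ge a+1$. It also solves the list version of the problem.
\item A matching $\Omega(\Lambda)$ lower bound for randomized algorithms, for all $2\le a<k$.
\item A decomposition into $k$ forests of diameter $O(\lceil1/\eps\rceil)$, for every $k\ge a+1$. The case $k=a+1$ proves the bounded diameter arboricity conjecture of Merker and Postle.
\item A deterministic \local{} algorithm that attains this diameter when $k\ge a+2$. It takes $O(\log n)$ rounds for constant $\eps$.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a loopless multigraph with $n$ vertices and maximum degree $\Delta$. A \emph{$k$-forest decomposition} ($k$-FD) colors the edges with $k$ colors so that no cycle is monochromatic. The least possible $k$ is the \emph{arboricity} of $G$. By a theorem of Nash-Williams \cite{NW}, the arboricity is at most $a$ if and only if
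\begin{equation}\label{eq:nw}
|E(X)|\le a(|X|-1)\qquad\text{for every nonempty }X\subseteq V,
\end{equation}
where $E(X)$ is the set of edges with both endpoints in $X$.

We consider this problem in the \local{} model \cite{Linial}. Vertices have distinct $O(\log n)$-bit IDs and private random bits. In each round they may send messages of any size to their neighbors. Computing an $a$-FD can take $\Omega(n)$ rounds \cite{HSV}, so one asks for $k=(1+\eps)a$ forests. The aim is to make both the running time and the \emph{excess} $k-a=\eps a$ small.

Barenboim and Elkin \cite{BE10} obtained $(2+\eps)a$ forests in $O(\frac{\log n}{\eps})$ rounds, and asked whether one can go below $2a$ \cite[Open Problem 11.10]{BE13}. Ghaffari and Su \cite{GS} reached excess $O(\sqrt{a\log n})$ in simple graphs. The strongest results we know of are those of Harris, Su and Vu \cite{HSV}. They reach excess $3$ in $\operatorname{poly}(\Delta,\log n)$ rounds, and excess $O(\log\Delta/\log\log\Delta)$ in $\operatorname{polylog}(n)/\eps$ rounds. The known lower bounds are $\Omega(\frac{\log n}{\log a}-\log^*n)$ for $O(a)$ forests \cite{BE10}, and $\Omega(1/\eps)$ in multigraphs \cite{HSV}.

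\paragraph{List Forest Decomposition}
In a \emph{list-forest decomposition} (LFD), each edge $e$ must take its color from a palette $Q(e)$, and again no cycle may be monochromatic. Seymour \cite{Seymour} proved that palettes of size $a$ always suffice. The distributed algorithms of \cite{HSV} need $\Omega(\min\{\log n,\sqrt{a\log\Delta}\})$ further colors in each palette. Constant excess is posed there as an open problem.

\paragraph{Low-Diameter Decompositions}
The \emph{diameter} of a decomposition is the length of its longest monochromatic path. With no excess, it cannot be bounded in terms of $a$. Merker and Postle \cite{MP} conjectured that with $a+1$ forests it can. They proved this for simple graphs with $a\le3$, and deduced that $\lceil4a/3\rceil$ forests suffice in general. Harris, Su and Vu showed that diameter $\Omega(1/\eps)$ is sometimes unavoidable. They attained $O(1/\eps)$ when the excess is $\Omega(\min\{\log n,\sqrt{a\log\Delta}\})$.

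\subsection{Summary of Results}

Throughout, $a$ is an upper bound on the arboricity, $k>a$ is an integer, and all vertices know $n$, $a$ and $k$. We write
\[
\eps=\frac ka-1,\qquad \Lambda=\frac{\log(1+\eps n)}{\log(1+\eps)}.
\]
We have $1\le\Lambda\le n$ and $\Lambda\le1+\log_{1+\eps}n$. Our first two results determine the round complexity.

\begin{theorem}\label{thm:alg}
If every palette has at least $k$ colors, then an LFD can be computed deterministically in $O(\Lambda)$ rounds. The algorithm also orients the edges so that each vertex has at most one outgoing edge of each color.
\end{theorem}

In particular, an $(a+1)$-FD takes $O(a\log n)$ rounds, whatever the maximum degree.

\begin{theorem}\label{thm:lower}
There is an absolute constant $K_0$ with the following property. Let $2\le a<k$ and $\Lambda\ge K_0$. Suppose an algorithm outputs a $k$-FD with probability at least $1/2$ on every $n$-vertex multigraph of arboricity at most $a$. Then it needs at least $\Lambda/K_0$ rounds. If $n\ge a^{71}$, this holds already for simple graphs.
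\end{theorem}

The case $a=1$ must be excluded, since a forest needs no decomposing. Our next result determines the diameter and proves the Merker--Postle conjecture, also for multigraphs.

\begin{theorem}\label{thm:diam}
Every multigraph of arboricity at most $a$ has a $k$-FD of diameter at most $90(\lceil1/\eps\rceil+1)$. In particular, it has an $(a+1)$-FD of diameter at most $90(a+1)$.
\end{theorem}

\begin{theorem}\label{thm:distdiam}
If $a+2\le k\le2a$, then a $k$-FD of diameter $O(1/\eps)$ can be computed deterministically in
\[
O\Bigl(\frac{\log n}{\eps}\Bigr)+\min\Bigl\{(2/\eps)^{O(1/\eps)},\ \tilde O\Bigl(\frac{\log^2n}{\eps^2}\Bigr)\Bigr\}
\]
rounds, where $\tilde O$ hides powers of $\log\log n$.
\end{theorem}

\begin{table}[H]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Source & Excess & Lists? & Rounds & Diameter\\
\hline\hline
\cite{HSV} & $3$ & No & $O(\Delta^2a\log^4n\log\Delta)$ & $\le n$\\
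\cite{HSV} & $\Omega(\log\Delta)$ & No & $O(\log^4n/\eps)$ & $O(\log n/\eps)$\\
\cite{HSV} & $\Omega(\log n)$ & No & $O(\log^3n/\eps)$ & $O(1/\eps)$\\
\cite{HSV} & $\Omega(\log n)$ & Yes & $O(\log^4n/\eps)$ & $O(\log n/\eps)$\\
\hline
Theorems \ref{thm:alg}, \ref{thm:lower} & $\ge1$ & Yes & $\Theta(\log(1+\eps n)/\eps)$ & $\le n$\\
Theorem \ref{thm:diam} & $\ge1$ & No & existence only & $O(1/\eps)$\\
Theorem \ref{thm:distdiam} & $\ge2$ & No & $\tilde O(\log^2n/\eps^2)$ & $O(1/\eps)$\\
\hline
\end{tabular}
\caption{Bounds for multigraphs with $\eps\le1$. The earlier algorithms are randomized and the new ones are deterministic.}
\end{table}

Theorem~\ref{thm:alg} can also serve as the first stage of the other algorithms in \cite{HSV}. Followed by their randomized diameter reduction, it gives diameter $O(\frac{\log n}{\eps})$ in $O(\frac{\log n}{\eps})$ rounds for excess at least $2$. It also supplies the low outdegree orientation that is the bottleneck of their star-forest algorithms.

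\paragraph{Note on what remains open}
We do not attain the optimal time and the optimal diameter together for all parameters. Theorem~\ref{thm:distdiam} needs excess $2$, and it matches the lower bound only when $1/\eps$ is constant or grows very slowly. We also prove no diameter bound for lists.

\subsection{Technical Summary: Peeling and Separated Roots}

\paragraph{Peeling Sets}
The algorithm of \cite{BE10} repeatedly removes single vertices of low degree, which costs a factor of two in the number of forests. We remove whole sets instead. A set can be removed if its incident edges still form $k$ forests after \emph{all other vertices are identified}. Such a coloring is safe however the remaining edges are colored. So we never have to follow a long monochromatic path, which is the main difficulty in \cite{HSV}.

We show that each vertex lies in such a set of radius $O(\Lambda)$, and we resolve overlaps by ID. This scheme of growing small solvable subgraphs and combining them by priority is due to Brandt, Maus, Narayanan, Schager and Uitto \cite{BMNSU}, who used it for matchings and hypergraph sinkless orientation. Our contribution here is the notion of solvability that makes it work for acyclicity.

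\paragraph{Separated Roots}
For Theorem~\ref{thm:diam}, orient the graph with outdegree at most $a$. With $a+1$ colors, each vertex has one spare \emph{token}, which lets it be a root in one color. We build the forests one at a time. The roots of each forest are token holders that are far apart along directed paths, yet reachable from everywhere in $O(a)$ steps. A long directed path then always retains a token for the next color.

Removing a forest may leave a vertex set too dense for the remaining colors, as in Lov\'asz's proof of the disjoint branchings theorem \cite{Lovasz}. We repair such sets and contract them. They have only $O(a)$ vertices, and the repairs use at most two thirds of their tokens.

\subsection{Preliminaries}

We write $N^\rho(X)$ for the set of vertices within distance $\rho$ of $X$. Two parallel edges form a cycle. Digraphs may have parallel arcs, and the terms forest, spanning tree and arboricity always ignore directions. Besides \eqref{eq:nw}, we use the following results.
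\begin{itemize}
\item \emph{List coloring} \cite{Seymour}. A multigraph of arboricity at most $k$ has an LFD whenever all palettes have at least $k$ colors.
\item \emph{Matroid union} \cite{Schrijver}. The edge sets that can be split into $j$ forests are the independent sets of a matroid.
\item \emph{Quasi-kernels} \cite{CL}. Every loopless digraph has an independent set that every node can reach by a directed path with at most two arcs. Such a set is called a quasi-kernel.
\item \emph{High girth} \cite{ES}. For $d\ge4$ and $g\ge3$, there is a $d$-regular simple graph of girth at least $g$ with at most $d^g$ vertices.
\end{itemize}

\section{Algorithm for List Forest Decomposition}

For $A\subseteq V$, let $G_A$ be the multigraph formed by the edges that meet $A$, with every endpoint outside $A$ replaced by one new vertex $*$. We call $A$ \emph{peelable} if $G_A$ has arboricity at most $k$. The empty set is peelable.

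For $X\subseteq A$, let $e_A(X)$ count the edges with an endpoint in $X$ and no endpoint in $A\setminus X$. These are the edges of $G_A$ spanned by $X\cup\{*\}$. Vertex sets avoiding $*$ already satisfy \eqref{eq:nw}. Hence $A$ is peelable if and only if $e_A(X)\le k|X|$ for all $X\subseteq A$.

\begin{lemma}\label{lem:extend}
Let $A$ be peelable, and let $\inc(Y)$ denote the number of edges of $G-A$ that meet $Y$. If $Y\subseteq V\setminus A$ is inclusion-minimal among the nonempty sets with $\inc(Y)\le k|Y|$, then $A\cup Y$ is peelable.
\end{lemma}
\begin{proof}
Let $X\subseteq A\cup Y$, and consider an edge counted by $e_{A\cup Y}(X)$. If it meets $A$, it is counted by $e_A(X\cap A)$. Otherwise it is an edge of $G-A$ that meets $Y$ but not $Y\setminus X$. Therefore
\[
e_{A\cup Y}(X)\le k|X\cap A|+\inc(Y)-\inc(Y\setminus X).
\]
If $X\cap Y=\emptyset$, the last two terms cancel. Otherwise minimality gives $\inc(Y\setminus X)\ge k|Y\setminus X|$, so they contribute at most $k|X\cap Y|$.
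\end{proof}

\begin{proposition}\label{prop:ball}
Let $\rho=\lceil\Lambda\rceil$. Every vertex $v$ belongs to a peelable subset of $N^\rho(v)$.
\end{proposition}
\begin{proof}
Let $A$ be a maximal peelable subset of $N^\rho(v)$, and suppose that $v\notin A$. Let $Y_i$ be the ball of radius $i$ around $v$ in $G-A$. For $i\le\rho$ we have $Y_i\subseteq N^\rho(v)\setminus A$. So $\inc(Y_i)>k|Y_i|$, since otherwise Lemma~\ref{lem:extend} would enlarge $A$ by a subset of $Y_i$.

All the edges counted by $\inc(Y_i)$ lie inside $Y_{i+1}$. Thus \eqref{eq:nw} gives $a(|Y_{i+1}|-1)>k|Y_i|$, that is, $|Y_{i+1}|>1+(1+\eps)|Y_i|$. Starting from $|Y_0|=1$, we get
\[
|Y_{\rho+1}|>\sum_{i=0}^{\rho+1}(1+\eps)^i>\frac{(1+\eps)^\Lambda-1}{\eps}=n,
\]
which is impossible.
\end{proof}

\begin{algorithm}[H]
\caption{\textsc{List\_Forest\_Decomposition}$(G)$}\label{alg:main}
\begin{algorithmic}[1]\small
\For{each vertex $v$ \textbf{in parallel}}
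\State Read $N^{\rho+1}(v)$ and choose a peelable set $A_v$ with $v\in A_v\subseteq N^\rho(v)$.
\State Choose an LFD $\phi_v$ of $G_{A_v}$.
\State Orient each tree of $\phi_v$ toward a root, taking $*$ as the root if it lies in the tree.
\State Send $A_v$, $\phi_v$ and the orientation to $N^{\rho+1}(v)$.
\EndFor
\For{each edge $e$ \textbf{in parallel}}
\State Let the \emph{owner} of $e$ be the vertex $v$ of smallest ID such that $e$ meets $A_v$.
\State Give $e$ the color and direction that its owner chose for it.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
The sets $A_v$ exist by Proposition~\ref{prop:ball}, and the colorings $\phi_v$ exist by Seymour's theorem. Both depend only on the edges that meet $N^\rho(v)$. So Algorithm~\ref{alg:main} takes $O(\rho)$ rounds and gives each edge a color from its palette.

Suppose that a cycle $C$ is monochromatic. Let $v$ have the smallest ID among the vertices for which $A_v$ meets $C$. Then $v$ owns every edge of $C$ that meets $A_v$. These edges contain a cycle of $G_{A_v}$: either $C$ itself, or a maximal subpath of $C$ inside $A_v$ together with the two edges joining it to $*$. This contradicts the choice of $\phi_v$.

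Finally, fix a vertex $x$, and let $v$ have the smallest ID with $x\in A_v$. If an edge at $x$ has an owner $u\ne v$, then $u$ has a smaller ID than $v$, so $x\notin A_u$. Such an edge points to $*$ in $G_{A_u}$, and hence to $x$ in $G$. So $v$ owns all the outgoing edges of $x$, and they have distinct colors.
\end{proof}

The proof does not use that $a$ is an integer. It applies to any real $a<k$ that satisfies \eqref{eq:nw}.

\section{Forest Decompositions of Low Diameter}\label{sec:diam}

It suffices to prove Theorem~\ref{thm:diam} for $k=a+1$. For larger $k$, divide the forests of an $a$-FD into $k-a$ groups of at most $\lceil1/\eps\rceil$ forests each, and give every group its own extra color.

So in this section $k=a+1$, and we set $R=9k$. We fix an orientation of $G$ with outdegree at most $a$, obtained for instance by rooting the forests of an $a$-FD.

\subsection{Dense Sets and Exchanges}

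A set $Y$ of at least two nodes in a digraph $D$ is \emph{$r$-dense} if $D[Y]$ is strongly connected and has at least $r(|Y|-1)$ arcs.

\begin{lemma}\label{lem:dense}
Let $D$ be a loopless digraph with outdegree at most $r$.
\begin{enumerate}
\item[(a)] If a nonempty set $X$ contains no $r$-dense set, then $D[X]$ has at most $r(|X|-1)$ arcs.
\item[(b)] If $Y$ is an inclusion-minimal $r$-dense set, then $D[Y]$ contains $r$ disjoint spanning trees.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $X_0$ be a strong component of $D[X]$ with no arc to the rest of $X$. It spans at most $r(|X_0|-1)$ arcs, and every other arc of $D[X]$ has its tail in $X\setminus X_0$.

For (b), take any $r(|Y|-1)$ arcs of $D[Y]$. By (a) and Nash-Williams' theorem, they split into $r$ forests. By counting, each forest is a spanning tree.
\end{proof}

The next lemma is a standard property of matroid partition (see \cite{Schrijver}). We include the short proof.

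\begin{lemma}\label{lem:exchange}
Let $J$ be a multigraph of arboricity at most $r$. Let $F$ be a forest in $J$ such that $J-F$ contains $r-1$ disjoint spanning trees. Then $J$ can be partitioned into $r-1$ spanning trees and a forest $F'$, so that each edge of $F$ has both ends in one component of $F'$.
\end{lemma}
\begin{proof}
The unions of $r-1$ disjoint spanning trees of $J$ are the bases of a matroid. Let $\mathcal N$ be its dual, so that $F$ is independent in $\mathcal N$. Some base of $\mathcal N$ is a forest. Indeed, split $J$ into $r$ forests, extend the union of $r-1$ of them to a base of the original matroid, and take the complement.

Among the bases of $\mathcal N$ that are forests, choose $F'$ to maximize $|F'\cap F|$. Suppose that $e\in F$ joins two components of $F'$. The forest $F'+e$ contains a circuit of $\mathcal N$, and this circuit has an element $e'\notin F$. Then $F'+e-e'$ is a better choice, a contradiction.
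\end{proof}

\subsection{The Invariants}

We finish the colors in the order $k,k-1,\dots,1$, one in each phase. While the colors $1,\dots,r$ are still \emph{open}, the state consists of:
\begin{itemize}
\item a partition of $V$ into \emph{blocks};
\item a partial edge coloring, in which every edge inside a block is colored;
\item a set $M_c\subseteq V$ of \emph{marked} vertices for each finished color $c>r$.
\end{itemize}
Let $H$ be the digraph whose nodes are the blocks and whose arcs are the uncolored edges. For a block $B$, define its \emph{weight}, its number of \emph{tokens} and its number of \emph{marks} by
\[
w(B)=|B|,\qquad t(B)=r-\operatorname{outdeg}_H(B),\qquad p(B)=\sum_{c>r}|M_c\cap B|.
\]
These extend additively to sets of blocks and to paths in $H$. We maintain four conditions.
\begin{itemize}
\item[(I1)] Each block induces a strongly connected subgraph of $G$. Each color class is a forest. Open colors appear only inside blocks, and finished colors have diameter at most $90k$.
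\item[(I2)] $H$ has no $r$-dense set.
\item[(I3)] Each block has $w(B)\le3k$, $t(B)\ge0$ and $t(B)+p(B)\ge(w(B)+2)/3$.
\item[(I4)] A directed path in $H$ of weight at most $R$ contains at most one vertex of each $M_c$. This includes paths consisting of one block.
\end{itemize}
Initially $r=k$, the blocks are single vertices and no edge is colored. Then (I2) follows from \eqref{eq:nw}, and (I3) holds because each vertex has a token. When $r=0$, the condition $t(B)\ge0$ says that every edge is colored. So it remains to go from $r\ge1$ to $r-1$. Algorithm~\ref{alg:phase} outlines this phase.

\begin{algorithm}[H]
\caption{\textsc{Finish\_Color}$(r)$}\label{alg:phase}
\begin{algorithmic}[1]\small
\State Choose a set $U$ of root blocks, and a forest $F$ of shortest paths to $U$ (Section~\ref{sec:roots}).
\State Put each block in a part of its own.
\While{a \textsc{Cut} or \textsc{Merge} operation applies}
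\State Perform it, updating $F$ and the parts (Section~\ref{sec:repair}).
\EndWhile
\State Give $F$ color $r$, and give the other arcs inside parts colors $1,\dots,r-1$.
\State Make the parts the new blocks.
\end{algorithmic}
\end{algorithm}

Until the last two lines, $H$, $t$ and $p$ refer to the state at the start of the phase.

\subsection{Choosing the Roots}\label{sec:roots}

Form an auxiliary digraph on the blocks with $t(B)\ge1$. It has an arc from $B$ to $B'\ne B$ if $H$ has a directed path from $B$ to $B'$ of weight at most $R$. Let $U$ be a quasi-kernel of this digraph, and let $M_r$ consist of one vertex from each block of $U$. Since $U$ is independent, (I4) also holds for $c=r$. We write $p'$ for the number of marks when $M_r$ is included.

A \emph{chain} is a sequence $X_1,\dots,X_\ell$ of sets of blocks such that each $H[X_i]$ is strongly connected and $H$ has an arc from $X_i$ to $X_{i+1}$ for each $i<\ell$. The sets may overlap. The weight of a chain is the weight of its union.

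\begin{observation}\label{obs:chain}
A chain of weight at most $R$ contains at most one vertex of each of $M_r,\dots,M_k$. In particular, its union $X$ has $p'(X)\le k-r+1$.
\end{observation}
\begin{proof}
Any two blocks of the chain are joined, in at least one direction, by a directed path within $X$. Now apply (I4).
\end{proof}

Let $h(B)$ be the least weight of a directed path from $B$ to a block of $U$.

\begin{lemma}\label{lem:h}
Every block has $h(B)\le21k$.
\end{lemma}
\begin{proof}
Let $X$ be the set of blocks reachable from $B$. It spans all of its outgoing arcs. By Lemma~\ref{lem:dense}(a), there are fewer than $r|X|$ of these, so some block in $X$ has a token.

Follow a path from $B$, stopping just before the first block with a token. By (I3) and (I4), a prefix of this path with weight $W\le R$ has $W/3<k$, since it has no tokens and at most $k$ marks. Adding one block to such a prefix keeps its weight below $6k\le R$. By induction, the whole path has weight less than $3k$. From the next block, $U$ can be reached with weight at most $2R$.
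\end{proof}

For $B\notin U$, let $f(B)$ be the first arc of a lightest path from $B$ to $U$. Its head $B'$ satisfies
\begin{equation}\label{eq:drop}
h(B')=h(B)-w(B).
\end{equation}
We start with $F=\{f(B):B\notin U\}$.

\subsection{Repairing the Forest}\label{sec:repair}

We maintain a set $F$ of arcs of $H$ and a partition of the blocks into \emph{parts}. For a part $Z$, let $F[Z]$ be the set of arcs of $F$ inside $Z$. Its components, including isolated blocks, are the \emph{pieces} of $Z$. For a piece $K$, put $h(K)=\min_{B\in K}h(B)$. Every part will satisfy the following.
\begin{itemize}
\item[(P1)] $w(Z)\le3k$ and $H[Z]$ is strongly connected. The arcs of $H[Z]$ are partitioned into the forest $F[Z]$ and $r-1$ spanning trees.
\item[(P2)] At most one arc of $F$ leaves $Z$ from any piece $K$. If there is one, it is the \emph{exit} of $K$, and it equals $f(B)$ for some $B\in K$ with $h(B)=h(K)$. A piece with no exit is \emph{rooted}. A rooted piece contains a block of $U$ or has at least two blocks.
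\item[(P3)] The number $t'(Z):=t(Z)-\#\{\text{rooted pieces of }Z\}$ is nonnegative.
\end{itemize}
These hold at the start, when each part is a single block. Let $H'$ be the digraph on the parts formed by the arcs of $H-F$ between distinct parts.

\begin{lemma}\label{lem:parts}
Under \textup{(P1)--(P3)}, the set $F$ is a forest. Moreover, every part $Z$ satisfies
\[
\operatorname{outdeg}_{H'}(Z)=r-1-t'(Z)\qquad\text{and}\qquad t'(Z)+p'(Z)\ge\frac{w(Z)+2}{3}.
\]
\end{lemma}
\begin{proof}
Each piece has at most one exit, and by \eqref{eq:drop} it leads to a piece with smaller $h$. So the exits form a forest on the pieces, and $F$ is a forest.

Suppose $Z$ has $m$ blocks and $j$ pieces, of which $j_0$ are rooted. Its blocks have $rm-t(Z)$ outgoing arcs in $H$. Of these, $(r-1)(m-1)+(m-j)$ lie inside $Z$, and $j-j_0$ are exits. The number remaining is $r-1-t(Z)+j_0=r-1-t'(Z)$.

We claim that at most $\frac23(m-1)$ pieces have two or more blocks. For $m=1$ this is clear, and for $m\ge3$ we have $\lfloor m/2\rfloor\le\frac23(m-1)$. For $m=2$, the set $Z$ is not $r$-dense by (I2). It therefore spans at most $r-1$ arcs, and $F[Z]$ is empty. This proves the claim.

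By (P2), it follows that $j_0\le|U\cap Z|+\frac23(m-1)$. Also $p'(Z)=p(Z)+|U\cap Z|$. Summing (I3) over the blocks of $Z$ now gives
\[
t'(Z)+p'(Z)\ge\frac{w(Z)+2m}{3}-\frac{2(m-1)}{3}=\frac{w(Z)+2}{3}.\qedhere
\]
\end{proof}

There are two operations.
\begin{itemize}
\item \textsc{Cut}: if $t'(Z)\ge1$ and a piece of $Z$ with at least two blocks has an exit, remove that exit from $F$.
\item \textsc{Merge}: if $Y$ is an inclusion-minimal $(r-1)$-dense set of $H'$, replace the parts of $Y$ by their union $Z$, and update $F$ as in the next proposition.
\end{itemize}
It is immediate that \textsc{Cut} preserves (P1)--(P3).

\begin{proposition}\label{prop:merge}
\textsc{Merge} can be carried out so that \textup{(P1)--(P3)} still hold. It changes $F$ only on arcs whose tails are in $Z$.
\end{proposition}
\begin{proof}
We first bound $w(Z)$. The parts of $Y$ have total outdegree at least $(r-1)(|Y|-1)$ in $H'$. By Lemma~\ref{lem:parts}, their values of $t'$ sum to at most $r-1$.

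A directed path in $H'[Y]$ is a chain. If its weight $W$ is at most $R$, then Lemma~\ref{lem:parts} and Observation~\ref{obs:chain} give
\[
W/3<(r-1)+(k-r+1)=k.
\]
Each part has weight at most $3k$. So, by induction on prefixes, every directed path in $H'[Y]$ has weight less than $3k$. Since $H'[Y]$ is strongly connected, any two vertices in $Z$ lie on such a path. Hence $Z$ contains at most one vertex of each $M_c$, and $p'(Z)\le k-r+1$. Summing the inequality of Lemma~\ref{lem:parts} over $Y$ gives $w(Z)<3k$.

Next we partition $H[Z]$, which is strongly connected. By Lemma~\ref{lem:dense}(b), $H'[Y]$ has $r-1$ disjoint spanning trees. Joined to the trees inside the parts, they give $r-1$ disjoint spanning trees of $H[Z]$ that avoid $F$. By (I2) and Lemma~\ref{lem:dense}(a), $H[Z]$ has arboricity at most $r$. Apply Lemma~\ref{lem:exchange} to the forest $F[Z]$, and replace $F[Z]$ by the resulting forest $F'$. This establishes (P1).

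Each new piece $K$ is a union of old pieces. If one of them was rooted, make $K$ rooted by removing from $F$ all arcs that leave $Z$ from $K$.

Otherwise, take an old piece in $K$ with smallest $h$, and let $f(B)$ be its exit. Then $h(B)=h(K)$, so the head of $f(B)$ is not in $K$, by \eqref{eq:drop}. Nor is the head elsewhere in $Z$, because every arc of the old $F[Z]$ has both ends in one new piece. Keep $f(B)$ as the exit of $K$, and remove from $F$ the other arcs that leave $Z$ from $K$.

Now (P2) holds. The number of rooted pieces has not increased, so (P3) holds too.
\end{proof}

Each \textsc{Merge} reduces the number of parts, and between merges each \textsc{Cut} shrinks $F$. So the loop in Algorithm~\ref{alg:phase} terminates.

\subsection{Putting Everything Together}

\begin{lemma}\label{lem:length}
Suppose that no \textsc{Cut} applies. Let $K_1,\dots,K_{\ell+1}$ be pieces such that the exit of $K_i$ leads to $K_{i+1}$ for each $i\le\ell$. Then their total weight is at most $45k$.
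\end{lemma}
\begin{proof}
Call $K_i$, for $i\le\ell$, \emph{small} if it is a single block and \emph{large} otherwise. The value of $h$ decreases along the sequence, and after a small piece it drops by at least the weight of that piece. By Lemma~\ref{lem:h}, the small pieces have total weight at most $21k$.

Let $X_i=K_i$ if $K_i$ is small, and let $X_i$ be the part containing $K_i$ if it is large. In the second case $t'(X_i)=0$, because no \textsc{Cut} applies. Lemma~\ref{lem:parts} then gives $w(X_i)<3p'(X_i)$.

The sequence $X_1,\dots,X_\ell$ is a chain. Split it greedily into maximal consecutive runs of weight at most $R$. A run has at most $k$ marks by Observation~\ref{obs:chain}. So the distinct parts that contain its large pieces have total weight less than $3k$.

Every run except the last has weight more than $R-3k=6k$. Its small pieces therefore have weight more than $3k$, and there are at most $7$ runs. Hence the large pieces have total weight at most $21k$. Finally, $w(K_{\ell+1})\le3k$.
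\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
When the loop ends, give $F$ color $r$, and give the $r-1$ spanning trees of each part the colors $1,\dots,r-1$. Make the parts the new blocks. The functions $t'$ and $p'$ and the digraph $H'$ now play the roles of $t$, $p$ and $H$. We check the invariants for $r-1$.

Condition (I2) holds because no \textsc{Merge} applies. Condition (I3) follows from (P1), (P3) and Lemma~\ref{lem:parts}. A directed path in $H'$ is a chain, so (I4) follows from Observation~\ref{obs:chain}.

For (I1), the new blocks are strongly connected by (P1). Each color $c\le r$ consists of a forest inside the old blocks together with a forest on the old blocks, so it is a forest. The colors below $r$ appear only inside the new blocks.

It remains to consider a path of color $r$. Each of its edges lies inside a piece or is an exit. So it projects to a path in the forest that the exits form on the pieces. Since a piece has at most one exit, this projection is a union of two directed paths. By Lemma~\ref{lem:length}, the original path has at most $90k$ vertices.
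\end{proof}

\section{Distributed Diameter Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:distdiam}]
Let $s=k-a\ge2$. Use Theorem~\ref{thm:alg} to obtain $a+\lfloor s/2\rfloor$ rooted forests in $O(\frac{\log n}{\eps})$ rounds. Divide them into $\lceil s/2\rceil$ groups of at most $b=O(1/\eps)$ forests each. Each group has arboricity and outdegree at most $b$. We apply Section~\ref{sec:diam} to all groups in parallel, giving each one extra color. From now on we consider one group.

A \emph{sweep} visits the vertices one at a time in a fixed order. A block is visited at its vertex of smallest ID. Each of the $b+1$ phases uses three sweeps.

The first two sweeps find the quasi-kernel, following \cite{CL}. The first adds a block with a token to a set $U_0$ if it has no auxiliary arc to an earlier member of $U_0$. The second visits $U_0$ in reverse order, and adds a block to $U$ if it has no auxiliary arc to a current member of $U$. Then $U$ is independent, and every node of the auxiliary digraph reaches it in at most two steps. By Lemma~\ref{lem:h}, $h$ and $f$ can now be computed in $O(b)$ rounds.

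The third sweep, on visiting $v$, performs operations that involve the part of $v$ until none applies. We claim that no operation applies after this sweep. Suppose that one applies to a set $Y$ of parts, and let $v$ be the last vertex visited in their union. A later visit changes only parts that end up together with the visited vertex, so it changes no part of $Y$. Whether the operation applies depends only on the parts of $Y$ and their outgoing arcs. So it applied at the end of the visit to $v$, a contradiction.

Blocks and parts are strongly connected and have $O(b)$ vertices. Store the state of each arc at its tail. Then, for some $L=O(b)$, a visit to $v$ reads only vertices that $v$ can reach in $L$ directed steps. It changes only vertices that can both reach $v$ and be reached from $v$ in $L$ steps. There are two ways to parallelize the sweeps.

First, color the vertices so that any two joined by a directed path of length at most $2L$ get different colors. The conflict digraph has outdegree at most $D=(b+1)^{2L}$. Linial's algorithm \cite{Linial}, with each vertex avoiding only its out-neighbors as in \cite{BE10}, finds such a coloring with $O(D^2)$ colors in $O(L\log^*n)$ rounds. Visits to vertices of one color do not interact. If we order the vertices by color, all the sweeps together take $O(bLD^2)=(2/\eps)^{O(1/\eps)}$ rounds.

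Alternatively, consider the graph that joins vertices at distance at most $2L$. Ghaffari and Grunau \cite{GG} partition its vertices into $O(\log n)$ classes whose components have diameter $O(\log n)$. This takes $\tilde O(L\log^2n)$ rounds, deterministically. Order the vertices by class and then by ID. Each component of a class simulates its own visits in $O(L\log n)$ rounds. All the sweeps together then take $O(bL\log^2n)$ rounds.
\end{proof}

\section{Lower Bounds on Round Complexity}

The lower bound of \cite{HSV} uses one cycle made of long paths of parallel edges. We place such paths on all the edges of a graph of high girth. Every coloring of the resulting graph has a short monochromatic cycle, although the neighborhood of that cycle has arboricity at most $a$.

Let $q=1+\eps$, $d=\lceil24q^2\rceil$ and $g_0=10^5$. Let $g\ge g_0$ and $\ell\ge1$ be integers with
\begin{equation}\label{eq:params}
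(\ell-1)\eps q\le1/12\qquad\text{and}\qquad\ell\,d^{35g}\le n.
\end{equation}
Take a $d$-regular graph $\Gamma$ of girth at least $g$ on $N\le d^g$ vertices. Replace each edge by a path of $\ell$ \emph{links}. One link on each path is \emph{light} and consists of $\lfloor a/2\rfloor$ parallel edges. The others are \emph{heavy} and consist of $a$ parallel edges. Call this multigraph $G_1$. Deleting its light links leaves one component for each vertex of $\Gamma$, which we call the \emph{spider} of that vertex.

For multigraphs, let $G=G_1$ and $\sigma=1$. For simple graphs, let $\sigma=a$ and assume that $a\le d^g$. In that case form $G$ by replacing each vertex of $G_1$ with $a$ copies, and each link of multiplicity $\mu$ with a simple $\mu$-regular bipartite graph between the copies. In both cases $G$ has $\sigma N(1+(\ell-1)d/2)\le\ell\,d^{2g+1}$ vertices. For $X\subseteq V(\Gamma)$, let $G(X)$ be the subgraph of $G$ induced by all copies of the vertices in the spiders of $X$.

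\begin{lemma}\label{lem:cycle}
For every coloring of $G$ with $k$ colors, there is a walk $W$ of length $30g$ in $\Gamma$ such that $G(V(W))$ contains a monochromatic cycle.
\end{lemma}
\begin{proof}
A monochromatic cycle of heavy edges lies in one spider, so we may assume there is none. For each color $c$, form $J_c$ by contracting the heavy edges of color $c$ and keeping only the light edges of color $c$. By \eqref{eq:params} and the choice of $d$,
\[
\sum_c|V(J_c)|=\sigma N\Bigl(k+\frac d2(\ell-1)\eps a\Bigr)\le\frac{\sigma Nda}{12q},
\qquad
\sum_c|E(J_c)|=\frac{\sigma Nd}{2}\Bigl\lfloor\frac a2\Bigr\rfloor\ge\frac{\sigma Nda}{6}.
\]
So some $J_c$ has at least $2q$ times as many edges as vertices. It then has a subgraph $J$ of minimum degree at least $2q$. Since $2q>2$, this minimum degree is at least $\beta+1$, where $\beta=\max\{2,q\}$.

Each vertex of $J$ contains an endpoint of a light edge, and $d\le25q^2\le\beta^7$. Hence $|V(J)|\le\sigma Nd\le\beta^{14g+7}$. If $J$ had no cycle of length at most $2j$, a breadth-first search would find at least $\beta^j$ vertices. So $J$ has a cycle of length at most $28g+16\le30g$. It expands to a cycle of color $c$ in $G$ with at most $30g$ light edges. The spiders that this cycle visits lie on a walk of length $30g$.
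\end{proof}

\begin{lemma}\label{lem:legal}
Let $W$ be a walk of length $30g$ in $\Gamma$. Let $\rho=\lfloor g/10\rfloor$, and let $X$ be the set of vertices of $\Gamma$ within distance $\rho$ of $W$. Then $G(X)$ has arboricity at most $a$.
\end{lemma}
\begin{proof}
Take every $\rho$-th vertex of $W$ as a center, so that there are at most $400$ centers. A breadth-first forest from the centers spans $\Gamma[X]$ and has depth at most $2\rho$. Since $8\rho+2<g$, no other edge has both ends in one tree, and at most one edge joins any two trees. There are thus at most $\binom{400}{2}<g$ other edges, and they form a second forest.

In $G_1$, use $\lfloor a/2\rfloor$ colors on the light links of the first forest, and $\lfloor a/2\rfloor$ different colors on those of the second. Use each of the $a$ colors once on each heavy link. This is an $a$-FD of the spiders of $X$ and the links between them, which settles the case $\sigma=1$.

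For $\sigma=a$, let $Y$ be a nonempty vertex set of $G(X)$. Suppose it contains $y_x$ copies of each vertex $x$ of $G_1$, and let $Y_j=\{x:y_x\ge j\}$. A link $xx'$ of multiplicity $\mu$ contributes at most $\mu\min\{y_x,y_{x'}\}$ edges inside $Y$. Summing over the nonempty sets $Y_j$, we get
\[
|E_G(Y)|\le\sum_j|E_{G_1}(Y_j)|\le\sum_ja(|Y_j|-1)\le a(|Y|-1).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rounds}
An algorithm as in Theorem~\ref{thm:lower} needs more than $(\rho-1)\ell$ rounds.
\end{proposition}
\begin{proof}
Suppose it uses $T\le(\rho-1)\ell$ rounds. As in \cite{HSV}, give the vertices independent random IDs, here from $\{1,\dots,n^3\}$. The output at an edge is a function of its radius-$T$ view, including IDs and random bits. Whenever this function does not return a valid color, we define it to be color $1$.

Evaluate this function on $G$. There are at most $d^{31g}$ walks of length $30g$ in $\Gamma$. By Lemma~\ref{lem:cycle}, there is a fixed walk $W$ such that $G(V(W))$ contains a monochromatic cycle with probability at least $d^{-31g}$.

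Let $X$ be as in Lemma~\ref{lem:legal}. Any vertex outside $G(X)$ is at distance at least $(\rho+1)\ell-2(\ell-1)\ge T+2$ from $G(V(W))$. So the edges of $G(V(W))$ have the same views in $G(X)$ as in $G$.

Now take $d^{32g}$ disjoint copies of $G(X)$. By \eqref{eq:params}, we can add isolated vertices to reach exactly $n$ vertices. This graph has arboricity at most $a$, and it is simple if $\sigma=a$. The copies are colored independently, so all of them avoid a monochromatic cycle with probability at most $\exp(-d^g)<1/10$. But the IDs are distinct with probability at least $9/10$, so a correct algorithm succeeds with probability at least $9/20$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We have $d\le96$ if $\eps<1$, and $d\le q^7$ if $\eps\ge1$. In either case, $n<d^{35g_0}$ implies $\Lambda=O(1)$. Taking $K_0$ large, we may therefore assume that $n\ge d^{35g_0}$. Set
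\[
\ell=\min\Bigl\{1+\Bigl\lfloor\frac1{12\eps q}\Bigr\rfloor,\ \Bigl\lfloor\frac n{d^{35g_0}}\Bigr\rfloor\Bigr\},
\]
and let $g$ be the largest integer with $\ell\,d^{35g}\le n$. Then $g\ge g_0$, condition \eqref{eq:params} holds, and $d^{70g}>n/\ell$. Proposition~\ref{prop:rounds} gives a lower bound of $\Omega(\ell g)$ rounds.

If $\eps\ge1$, then $\ell=1$ and $g=\Omega(1+\log_qn)$. If $\eps<1$, then either $\ell=\Omega(n)$, or else $\ell=\Theta(1/\eps)$ and $g=\Omega(\log(2+\eps n))$. In every case $\ell g=\Omega(\Lambda)$.

Finally, $\eps\ge1/a$ gives $\ell\le a$. So if $n\ge a^{71}$, then $d^{70g}>a^{70}$, and the construction for simple graphs is available.
\end{proof}

\begin{thebibliography}{BMN+25}
\small
\bibitem[BE10]{BE10} L. Barenboim and M. Elkin. Sublogarithmic distributed MIS algorithm for sparse graphs using Nash-Williams decomposition. \emph{Distributed Computing}, 22:363--379, 2010.
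\bibitem[BE13]{BE13} L. Barenboim and M. Elkin. \emph{Distributed Graph Coloring: Fundamentals and Recent Developments}. Morgan \& Claypool, 2013.
\bibitem[BMN+25]{BMNSU} S. Brandt, Y. Maus, A. Narayanan, F. Schager, and J. Uitto. On the locality of Hall's theorem. In \emph{SODA}, 2025. arXiv:2501.03649.
\bibitem[CL74]{CL} V. Chv\'atal and L. Lov\'asz. Every directed graph has a semi-kernel. In \emph{Hypergraph Seminar}, Lecture Notes in Mathematics 411, page 175. Springer, 1974.
\bibitem[ES63]{ES} P. Erd\H{o}s and H. Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe}, 12:251--257, 1963.
\bibitem[GG24]{GG} M. Ghaffari and C. Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. In \emph{FOCS}, 2024. arXiv:2410.19516.
\bibitem[GS17]{GS} M. Ghaffari and H.-H. Su. Distributed degree splitting, edge coloring, and orientations. In \emph{SODA}, 2017.
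\bibitem[HSV21]{HSV} D. G. Harris, H.-H. Su, and H. T. Vu. On the locality of Nash-Williams forest decomposition and star-forest decomposition. In \emph{PODC}, 2021. Extended version: arXiv:2009.10761.
\bibitem[Lin92]{Linial} N. Linial. Locality in distributed graph algorithms. \emph{SIAM J. Comput.}, 21:193--201, 1992.
\bibitem[Lov76]{Lovasz} L. Lov\'asz. On two minimax theorems in graph. \emph{J. Combin. Theory Ser. B}, 21:96--103, 1976.
\bibitem[MP19]{MP} M. Merker and L. Postle. Bounded diameter arboricity. \emph{J. Graph Theory}, 90:629--641, 2019. arXiv:1608.05352.
\bibitem[NW64]{NW} C. St. J. A. Nash-Williams. Decomposition of finite graphs into forests. \emph{J. London Math. Soc.}, 39:12, 1964.
\bibitem[Sch03]{Schrijver} A. Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Chapter 42. Springer, 2003.
\bibitem[Sey98]{Seymour} P. D. Seymour. A note on list arboricity. \emph{J. Combin. Theory Ser. B}, 72:150--151, 1998.
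\end{thebibliography}

\end{document}
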